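# A vector-valued potential and the scalar curvature rigidity of hemispheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every dimension, Gromov's conjecture that spherical balls of radius at least $\pi/2$ are length extremal for scalar curvature, and we determine the equality case. In contrast to earlier sharp results, nothing is assumed about the boundary. The proof uses an umbilic second fundamental form with values in the tangent bundle of hyperbolic space, which moves the unknown boundary mean curvature into the interior and absorbs it there.

## 1. Introduction

Comparison theorems for scalar curvature usually extend to manifolds with boundary only at the price of a mean curvature hypothesis. The model case is Llarull's theorem [Lla98]: a metric $g\ge g_0$ on the unit sphere $(S^n,g_0)$ with $\mathrm{scal}_g\ge n(n-1)$ equals $g_0$. Its versions for convex domains and bands [Lot21, CZ24, HLS23] all compare the mean curvature of the boundary with that of the model. Gromov conjectured that for large balls no such comparison is needed.

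**Conjecture** ([Gro18]). *A ball of radius at least $\pi/2$ in $S^n$ carries no metric $g\ge g_0$ with $\mathrm{scal}_g>n(n-1)$.*

Without boundary hypotheses, rigidity is known for the complement of two antipodal points when $n\geq3$ [HLS23, HKKZ25, BBHW24, WX25], and for bounded metrics on the complement of a finite set [CLZ24]. The closest result we know for hemispheres is due to Xie [Xie23], who proved the statement up to a Lipschitz constant that becomes optimal as $n\to\infty$. The hemisphere is delicate because Min-Oo's conjecture fails: its scalar curvature can be increased without changing the metric near the boundary [BMN11].

Here we prove the conjecture, together with its extension to maps of nonzero degree.

Let $n\ge2$, let $x_0,\dots,x_n$ be the coordinates of $\mathbb R^{n+1}$, and let $S^n_+=S^n\cap\{x_0>0\}$ be the *open* hemisphere.

**Theorem 1.** *Let $(M,g)$ be a connected spin $n$-manifold without boundary, not necessarily complete, with $\mathrm{scal}_g\ge n(n-1)$. Suppose that there is a smooth proper $1$-Lipschitz map $f\colon(M,g)\to(S^n_+,g_0)$ of nonzero degree. Then $g$ has constant sectional curvature $1$.*

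The map $f$ need not be an isometry. For the identity map we find all exceptions. Write $x_0=s\sin\varphi$ and $x_1=s\cos\varphi$, with $s>0$ and $0<\varphi<\pi$.

**Theorem 2.** *A metric $g\ge g_0$ on $S^n_+$ satisfies $\mathrm{scal}_g\ge n(n-1)$ if and only if, after a rotation of $S^n_+$,*
$$g=g_0+\beta(\varphi)\,s^2\,d\varphi^2$$
*for a smooth function $\beta\ge0$ on $(0,\pi)$. If $g$ extends continuously to some point of the edge $\{x_0=x_1=0\}$, then $g=g_0$.*

Call a subset of $S^n$ *rigid* if $g_0$ is the only metric $g\ge g_0$ on it with $\mathrm{scal}_g\ge n(n-1)$.

**Corollary 3.**

1. *A closed ball in $S^n$ is rigid if and only if its radius is at least $\pi/2$.*
2. *Let $P$ be a closed subset of a great hypersphere. Then $S^n\setminus P$ is rigid if and only if $P$ contains no great $(n-2)$-sphere. In particular, for $n\ge3$ the complement of any $n$ points is rigid.*

The proof has a parallel in the lock principle of Frenck, Hanke and Hirsch [FHH26]. They add to a Riemannian metric an artificial second fundamental form $k$, a multiple of $g$. It is chosen so that the dominant energy condition holds and an unfavorable mean curvature term is carried to a place where it can be absorbed.

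The potential in our Dirac operator can be read as $k=g\otimes\xi$, where $\xi$ is a section of a bundle $E$ of $n$ timelike directions. The norm of $\xi$ blows up towards the boundary, so it outweighs any mean curvature. It drops to zero over the pole, and the lower scalar curvature bound pays for the descent. The new point is the choice of $E$: it is the pullback of the tangent bundle of $S^n_+$ with its *hyperbolic* metric. For the right $\xi$, the dominant energy condition then factors into nonnegative terms, see (2.4).

Several tools come from elsewhere. Initial data with more than one timelike direction were studied by Hirsch, Payne and Zhang [HPZ26]. Dirac operators with potentials that blow up, and the limiting argument for the equality case, follow [CZ24, BBHW24]. Our boundary condition is of the type used in [Lot21, Bre24], and we compute the index by Witten's localization [Wit82].

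Section 4 shows, among other things, that arbitrary finite sets cannot be removed from the sphere.

## 2. Proof of Theorem 1

Orient $M$ so that $\deg f>0$. The metric $h=x_0^{-2}g_0$ on $S^n_+$ is hyperbolic. If $r$ is the $h$-distance from the pole, then $V:=1/x_0=\cosh r$. We regard functions and vector fields on $S^n_+$ as objects on $M$ by composing with $f$. Let $E=f^*TS^n_+$, with the metric and Levi-Civita connection of $h$. With gradient and Hessian taken with respect to $h$,
$$\operatorname{Hess}V=Vh,\qquad|\operatorname{grad}V|^2=V^2-1,\qquad|df(X)|_h\le V|X|_g.\tag{2.1}$$

Both $TM$ and $E$ are spin. Let $\mathcal S\to M$ be the real bundle associated with the representation $\Lambda^*\mathbb R^n$ of $\mathrm{Spin}(n)\times\mathrm{Spin}(n)$ given by the two Clifford actions $v\wedge{}\mp\iota_v$. It carries a metric connection and parallel Clifford multiplications $c$ by $TM$ and $b$ by $E$. Here $c(X)$ is skew, $b(\xi)$ is symmetric, and
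$$c(X)^2=-|X|^2,\qquad b(\xi)^2=|\xi|^2,\qquad c(X)b(\xi)=-b(\xi)c(X).$$

For positive orthonormal bases $(e_i)$ of $T_xM$ and $(\bar e_i)$ of $E_x$, the endomorphisms $\omega_i=c(e_i)b(\bar e_i)$ are commuting symmetric involutions. Each of their $2^n$ joint eigenspaces is a line. The product $\omega_1\cdots\omega_n$ does not depend on the bases and anticommutes with $c$ and $b$. Its eigenspaces define the even and odd spinors.

At each point we choose the bases so that
$$df(e_i)=V\mu_i\bar e_i,\qquad 1\ge\mu_1\ge\dots\ge\mu_{n-1}\ge|\mu_n|.$$

Put $(p\wedge q)\zeta=\langle q,\zeta\rangle p-\langle p,\zeta\rangle q$. For $i\ne j$, the curvature of $E$ is $R^E(e_i,e_j)=-V^2\mu_i\mu_j\,\bar e_i\wedge\bar e_j$, and $\bar e_i\wedge\bar e_j$ acts on $\mathcal S$ as $\frac12b(\bar e_i)b(\bar e_j)$. Hence the Dirac operator $D=\sum c(e_i)\nabla_{e_i}$ satisfies
$$D^2=\nabla^*\nabla+\tfrac14\mathrm{scal}_g+\mathcal R,\qquad\mathcal R=\tfrac14V^2\sum_{i\ne j}\mu_i\mu_j\,\omega_i\omega_j.\tag{2.2}$$

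For a section $\xi$ of $E$, set
$$B_\xi=D+\tfrac n2b(\xi),\qquad\nabla^\xi_X=\nabla_X-\tfrac12c(X)b(\xi),$$
$$\mathcal E_\xi=\mathrm{scal}_g+4\mathcal R+n(n-1)|\xi|^2+2(n-1)\sum_ic(e_i)b(\nabla_{e_i}\xi).\tag{2.3}$$
If $E$ were a trivial line bundle, the eigenvalues of $\mathcal E_\xi$ would be $2(\mu\pm|J|)$, where $\mu$ and $J$ are the energy and momentum densities of the initial data set $(g,\xi g)$. So $\mathcal E_\xi\ge0$ plays the role of the dominant energy condition.

The first lemma constructs the potential. Let $\cosh r_0=\sqrt n$. The set $K=\{r\le r_0\}\subset M$ is compact and has nonempty interior.

**Lemma 4.** *For $\xi_\infty=-\operatorname{grad}V$ we have*
$$\mathcal E_{\xi_\infty}=\mathrm{scal}_g-n(n-1)+V^2\sum_{i\ne j}(1-\mu_i\omega_i)(1-\mu_j\omega_j)\ \ge0.\tag{2.4}$$
*Moreover, for $\Lambda>r_0+1$ there are sections $\xi_\Lambda=-|\xi_\Lambda|\partial_r$ over $\{r<\Lambda\}$ with the following properties:*

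1. *$|\xi_\Lambda|\to\infty$ as $r\to\Lambda$.*
2. *$\xi_\Lambda\to\xi_\infty$ locally uniformly as $\Lambda\to\infty$.*
3. *$\mathcal E_{\xi_\Lambda}\ge\mathcal E_{\xi_\infty}-\varepsilon_\Lambda\mathbf 1_K$, where $\varepsilon_\Lambda\to0$ as $\Lambda\to\infty$.*

*Proof.* By (2.1) we have $|\xi_\infty|^2=V^2-1$ and $\nabla_{e_i}\xi_\infty=-V^2\mu_i\bar e_i$. With $y_i=\mu_i\omega_i$, formula (2.3) becomes
$$\mathcal E_{\xi_\infty}=\mathrm{scal}_g-n(n-1)+V^2\Big(n(n-1)-2(n-1)\sum_iy_i+\sum_{i\ne j}y_iy_j\Big).$$
This is the identity in (2.4). The sign follows because the operators $1-y_i$ commute and are nonnegative.

Fix a smooth function $q\ge0$ that vanishes near $r=0$ and equals $\cosh^nr/\sinh^{n-1}r$ for $r\ge r_0$. Put
$$p=\frac{q(r)}{\Lambda-r},\qquad\xi_\Lambda=\xi_\infty-p\,\partial_r .$$
Properties 1 and 2 are clear.

On hyperbolic space, $\nabla(p\,\partial_r)$ has an orthonormal eigenbasis $(v_a)$. The eigenvalues $\lambda_a$ are $p'$, once, and $p\coth r$, with multiplicity $n-1$. By (2.1), the endomorphism
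$$\sum_ic(e_i)\,b\big(\nabla_{e_i}(p\,\partial_r)\big)=\sum_a\lambda_a\,c(df^*v_a)\,b(v_a)$$
has norm at most $V\sum_a|\lambda_a|$. Therefore
$$\frac{\mathcal E_{\xi_\Lambda}-\mathcal E_{\xi_\infty}}{n-1}\ge2np\sinh r+np^2-2\cosh r\,\big(|p'|+(n-1)p\coth r\big).\tag{2.5}$$
On $K$ the right-hand side is $O(1/\Lambda)$. For $r\ge r_0$ we have $n\tanh r\ge(n-1)\coth r$, and so
$$p'=p\big(n\tanh r-(n-1)\coth r\big)+p^2/q>0.$$
The right-hand side of (2.5) then equals $p^2(n-2\tanh^{n-1}r)$, which is nonnegative. ∎

Let $\rho>0$ be a regular value of $r\circ f$. Then $W=\{r\le\rho\}\subset M$ is a compact manifold with boundary, and we denote its outer unit normal by $\nu$. Along $\partial W$ put $\chi=c(\nu)b(\partial_r)$. We call a spinor $\psi$ on $W$ *admissible* if $\chi\psi=\psi$.

The symmetric involution $\chi$ preserves parity, anticommutes with $c(\nu)$, and commutes with $c(X)$ for $X$ tangent to $\partial W$. Such an involution defines a local elliptic boundary condition, under which $B_\xi$ is self-adjoint with compact resolvent and smooth eigenspinors [BB16].

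The next lemma shows that a large $\xi$ outweighs the geometry of the boundary.

**Lemma 5.** *There is a constant $C_W$ with the following property. Suppose that $\xi=-|\xi|\partial_r$ along $\partial W$, and that $\psi$ is admissible with $B_\xi\psi=0$. Then*
$$\int_W\Big(4|\nabla^\xi\psi|^2+\langle\mathcal E_\xi\psi,\psi\rangle\Big)+\int_{\partial W}\big(2(n-1)|\xi|-C_W\big)|\psi|^2\le0.$$

*Proof.* The divergence of the $1$-form $X\mapsto\langle c(X)\psi,b(\xi)\psi\rangle$ is
$$2\langle D\psi,b(\xi)\psi\rangle-\sum_i\langle c(e_i)b(\nabla_{e_i}\xi)\psi,\psi\rangle.$$
For admissible $\psi$, the value of this form on $\nu$ is $|\xi||\psi|^2$. So every admissible $\psi$ satisfies
$$\int_W|B_\xi\psi|^2=\int_W\Big(|D\psi|^2+\tfrac{n^2}4|\xi|^2|\psi|^2+\tfrac n2\sum_i\langle c(e_i)b(\nabla_{e_i}\xi)\psi,\psi\rangle\Big)+\tfrac n2\int_{\partial W}|\xi||\psi|^2.\tag{2.6}$$

If $B_\xi\psi=0$, then $\nabla^\xi_X\psi=\nabla_X\psi+\frac1nc(X)D\psi$, and hence $|\nabla\psi|^2=|\nabla^\xi\psi|^2+\frac1n|D\psi|^2$. Integrating (2.2) gives
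$$\frac{n-1}n\int_W|D\psi|^2=\int_W\Big(|\nabla^\xi\psi|^2+\big\langle(\tfrac14\mathrm{scal}_g+\mathcal R)\psi,\psi\big\rangle\Big)-\int_{\partial W}\langle Q\psi,\psi\rangle.$$
Here $Q=\sum_ac(\nu)c(t_a)\nabla_{t_a}$ for an orthonormal frame $(t_a)$ of $\partial W$.

Since $\chi$ anticommutes with $c(\nu)c(t_a)$, the operator $Q\chi+\chi Q$ has order zero. It does not involve $\xi$, and $2\langle Q\psi,\psi\rangle=\langle(Q\chi+\chi Q)\psi,\psi\rangle$. Thus $4|\langle Q\psi,\psi\rangle|\le C_W|\psi|^2$. Inserting this into (2.6), multiplied by $4(n-1)/n$, proves the claim. ∎

**Lemma 6.** *For every section $\xi$ of $E|_W$ there is a nonzero even admissible spinor $\psi$ with $B_\xi\psi=0$.*

*Proof.* We show that the index of $B_\xi$, from even admissible spinors to odd spinors, is $\deg f$. The index does not depend on $\xi$. It is also unchanged when the metric and the connection are deformed in the interior of $W$.

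Choose a regular value $o$ of $f$ with $r(o)<\rho$. Take a vector field on the hyperbolic ball of radius $\rho$ that equals $\partial_r$ on the boundary and vanishes only at $o$, with derivative the identity there. Its pullback $\zeta$ has nondegenerate zeros at the points of $f^{-1}(o)$. Let $m_\pm$ be the number of these points at which $\pm\det df>0$.

After a deformation, the metric is Euclidean near each zero, the connection on $E$ is trivial there, and $\zeta(x)=\Theta x$. Here $\Theta$ is an orthogonal map whose determinant has the sign of $\det df$.

Let $L_t=D-t\,b(\zeta)$. Near a zero, $L_t^2$ agrees with the harmonic oscillator
$$-\Delta+t^2|x|^2-t\sum_ic(e_i)b(\Theta e_i)\quad\text{on }\mathbb R^n.$$
Its kernel is spanned by one Gaussian spinor, of parity $\det\Theta$, and the rest of its spectrum lies in $[2t,\infty)$. For admissible spinors supported outside a fixed neighborhood of the zeros, (2.6) gives $\|L_t\psi\|^2\ge2t\|\psi\|^2$ when $t$ is large.

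Choose cut-off functions $\phi_\alpha$ with $\sum\phi_\alpha^2=1$, one supported near each zero and one supported away from all zeros. Then
$$\sum_\alpha\|L_t(\phi_\alpha\psi)\|^2=\|L_t\psi\|^2+\sum_\alpha\big\||d\phi_\alpha|\psi\big\|^2.$$
Hence, for large $t$, we have $\|L_t\psi\|^2\ge t\|\psi\|^2$ on a subspace of codimension at most $m_+$ in the even admissible spinors. On the other hand, the cut-off even Gaussians span a space of dimension $m_+$ on which $\|L_t\psi\|\le\|\psi\|$.

By the min-max principle, $L_t^2$ has exactly $m_+$ eigenvalues below $t$ on even spinors. In the same way it has $m_-$ on odd spinors. For each nonzero eigenvalue, $L_t$ maps the even eigenspace isomorphically onto the odd one. So the index is $m_+-m_-=\deg f>0$. ∎

*Proof of Theorem 1.* **Step 1: a parallel spinor.** Choose regular values $\rho_j\to\infty$ of $r\circ f$, and let $W_j=\{r\le\rho_j\}$. By Lemma 4, there is $\Lambda_j>\rho_j$ such that $\xi_j:=\xi_{\Lambda_j}$ satisfies $2(n-1)|\xi_j|\ge C_{W_j}+1$ on $\partial W_j$. Lemmas 4–6 give even spinors $\psi_j\ne0$ on $W_j$ with
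$$\int_{W_j}\Big(4|\nabla^{\xi_j}\psi_j|^2+\langle\mathcal E_{\xi_\infty}\psi_j,\psi_j\rangle\Big)+\int_{\partial W_j}|\psi_j|^2\le\varepsilon_{\Lambda_j}\int_K|\psi_j|^2.\tag{2.7}$$

If $\psi_j$ vanished on $K$, it would be $\nabla^{\xi_j}$-parallel and zero on $\partial W_j$. Every component of $W_j$ has nonempty boundary, so $\psi_j$ would vanish identically. We may therefore normalize $\|\psi_j\|_{L^2(K)}=1$.

Let $K'\supset K$ be a compact connected smooth domain in $M$. A parallel section that vanishes on $K$ vanishes on $K'$, so Rellich's lemma yields
$$\|\psi\|_{H^1(K')}\le C\big(\|\nabla^{\xi_\infty}\psi\|_{L^2(K')}+\|\psi\|_{L^2(K)}\big).$$
Since $\xi_j\to\xi_\infty$ uniformly on $K'$, (2.7) shows that the $\psi_j$ are bounded in $H^1(K')$. A subsequence converges in $L^2_{\mathrm{loc}}$ to an even spinor $\psi\ne0$ on $M$ with
$$\nabla^{\xi_\infty}\psi=0,\qquad\mathcal E_{\xi_\infty}\psi=0.$$
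In particular, $\psi$ is smooth and vanishes nowhere.

**Step 2: the algebraic type of $\psi$.** Decompose $\psi(x)$ into joint eigenvectors of the $\omega_i$. By (2.4), on each nonzero component at most one of the $y_i=\mu_i\omega_i$ differs from $1$. Hence $\mu_1=\dots=\mu_{n-1}=1$.

If $\mu_n>-1$, the evenness of $\psi$ forces $\omega_i\psi=\psi$ for all $i$.

If $\mu_n=-1$, then exactly one $y_i$ equals $-1$ on each component. So $\psi=c(v)\sigma$ for some $v\in T_xM$, where $\sigma$ spans the line on which all $y_i=1$. In this case $V^{-1}df$ is an isometry, and we may choose the bases with $e_n$ parallel to $v$. Again $\omega_i\psi=\psi$ for all $i$.

In both cases, the isometry $U\colon T_xM\to E_x$ with $Ue_i=\bar e_i$ satisfies
$$b(UX)\psi=-c(X)\psi\quad\text{for all }X.\tag{2.8}$$
This equation determines $U$ and shows that it is smooth in $x$. We have $df=V\,UY$, where $Y$ is symmetric and $T:=I-Y$ is nonnegative of rank at most one.

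**Step 3: the curvature.** Let $z=U^{-1}\operatorname{grad}V$, so that $|z|^2=V^2-1$. By (2.8), the equation $\nabla^{\xi_\infty}\psi=0$ reads
$$\nabla_X\psi=\tfrac12c(X)c(z)\psi.\tag{2.9}$$
Differentiating (2.8) gives $b((\nabla_XU)Z)\psi=-\frac12[c(Z),c(X)c(z)]\psi$. By (2.8) again, this means
$$\nabla_XU=U\circ(X\wedge z).\tag{2.10}$$
Differentiating $Uz=\operatorname{grad}V$ and using (2.1), we obtain
$$\nabla_Xz=V^2YX-|z|^2X+g(X,z)z.\tag{2.11}$$

By (2.10), $U$ identifies the connection of $E$ with $\nabla_X+X\wedge z$. Comparing curvatures and inserting (2.11),
$$\begin{aligned}-V^2\,YX\wedge YZ&=R^g(X,Z)+Z\wedge\nabla_Xz-X\wedge\nabla_Zz+[X\wedge z,Z\wedge z]\\&=R^g(X,Z)-V^2(YX\wedge Z+X\wedge YZ)+|z|^2X\wedge Z.\end{aligned}$$
Thus $R^g(X,Z)=X\wedge Z-V^2\,TX\wedge TZ$. The last term vanishes because $T$ has rank at most one. So $g$ has constant curvature $1$. ∎

## 3. Proofs of Theorem 2 and Corollary 3

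*Proof of Theorem 2.* The metric $g_0$ is the sum of $s^2d\varphi^2$ and a term that does not involve $\varphi$. Hence the metrics in the statement are locally isometric to $g_0$, by a reparametrization of $\varphi$.

Conversely, let $g\ge g_0$ satisfy $\mathrm{scal}_g\ge n(n-1)$, and apply Section 2 with $f=\mathrm{id}$. Then $g_0=g(Y\cdot,Y\cdot)$ and $Y>0$. On the open set $O=\{T\ne0\}$ we write locally $T=\lambda\,e\otimes e$, with $|e|_g=1$ and $0<\lambda<1$. Outside $O$ we have $g=g_0$, so we may assume that $O\neq\emptyset$.

Let $w=|\psi|^2$. By (2.9) and (2.11),
$$\nabla w=-wz,\qquad\nabla^2w+wg=wV^2T.$$
In constant curvature $1$, the left-hand side of the second equation is a Codazzi tensor. On $O$ it equals $\tau\,e\otimes e$, where $\tau=wV^2\lambda$. Put $\kappa=\nabla_ee$. For $X\perp e$, the Codazzi equation for the pair $(X,e)$ gives
$$\nabla_Xe=0,\qquad X\tau=\tau\,g(X,\kappa).$$
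So $e^\perp$ is tangent to a totally geodesic foliation of $O$, and $g=g_0$ along its leaves. The identity $R^g(X,e)e=X$ becomes $\nabla_X\kappa=X+g(X,\kappa)\kappa$. It follows that on each leaf
$$\operatorname{Hess}(1/\tau)=-g_0/\tau.\tag{3.1}$$

The hyperbolic unit normal of a leaf is $Ue$. For $X\perp e$, equation (2.10) gives
$$\nabla_X(Ue)=g(z,e)\,UX=d\log V(Ue)\,df(X).$$
This says that the leaf is totally geodesic for $g_0=V^{-2}h$. Each leaf $L$ is therefore an open subset of a *page* $\Pi$, by which we mean the intersection of $S^n_+$ with a great hypersphere.

By (3.1), $1/\tau$ is the restriction to $L$ of a linear function on $\mathbb R^{n+1}$. So $\tau$ is bounded away from zero on $L$, and every limit point of $L$ in $\Pi$ lies in $O$. The leaf through such a point is tangent to $\Pi$. It is thus open in $\Pi$ and coincides with $L$. Since $\Pi$ is connected, $L=\Pi$.

A linear function that is positive on $\Pi$ restricts to a multiple of $x_0=1/V$. Hence $wV\lambda$ is constant on $L$. For $X\perp e$ we have $X\log V=g(z,X)=-X\log w$, so $wV$ is constant on $L$ as well. Therefore $\lambda$ is constant on each leaf.

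Two distinct great hyperspheres meet in a great $(n-2)$-sphere, which misses $S^n_+$ only if it lies in the equator. Since the leaves are disjoint, they all have the same boundary. After a rotation they are level sets of $\varphi$, with $g_0$-unit conormal $s\,d\varphi$. This gives the stated form of $g$, with $\beta=(1-\lambda)^{-2}-1$ on $O$ and $\beta=0$ elsewhere.

Finally, approach a point of the edge within the page at angle $\varphi$. Then $g-g_0$ converges to $\beta(\varphi)(\cos\varphi\,dx_0-\sin\varphi\,dx_1)^2$. This limit is independent of $\varphi$ only if $\beta\equiv0$. ∎

*Proof of Corollary 3.* (1) A closed ball of radius at least $\pi/2$ is a union of closed hemispheres, and each of these is rigid by Theorem 2.

A smaller ball can be written as $\{x_0\ge a\}$ with $a>0$. The metric $(\cosh t-x_0\sinh t)^{-2}g_0$ is the pullback of $g_0$ under a Möbius transformation. For small $t>0$ it is strictly larger than $g_0$ on this ball. Scaling it down slightly gives $g>g_0$ with $\mathrm{scal}_g>n(n-1)$.

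(2) Suppose that $P$ contains no great $(n-2)$-sphere. Apply Theorem 2 on both sides of the great hypersphere. In each case the edge has a point outside $P$, so $g=g_0$ on a dense set, and hence everywhere.

If instead $P\supset\{x_0=x_1=0\}$, then $g_0+s^2d\varphi^2$ is a metric of constant curvature $1$ on $S^n\setminus P$. ∎

## 4. Concluding remarks

We end with two complements and the questions that our method leaves open.

**(i) Llarull's theorem localizes to hemispheres.** Let $M$ be a closed spin $n$-manifold with $\mathrm{scal}_g\ge n(n-1)$, and let $f\colon M\to S^n$ be smooth of nonzero degree. Then $\sup\|df\|\ge1$ on the preimage of *every* open hemisphere. Otherwise we could scale $g$ down and apply Theorem 1 to a component of the preimage on which the degree is nonzero.

**(ii) Not every finite set can be removed.** Gromov has also asked which subsets can be removed from the sphere in Llarull's theorem [Gro23]. If $P$ is a closed subset of a closed hemisphere, Theorem 1 excludes metrics $g\ge g_0$ with $\mathrm{scal}_g>n(n-1)$ on $S^n\setminus P$. Some condition on $P$ is needed even for finite sets, as the following construction with many small negative masses shows.

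**Proposition 7.** *For $n\ge3$ there are a finite set $P\subset S^n$ and a metric $g\ge g_0$ on $S^n\setminus P$ with $\mathrm{scal}_g>n(n-1)$.*

*Proof.* Fix a smooth nonincreasing function $v\ge0$ on $(0,\infty)$ that vanishes on $[2,\infty)$ and equals $t^{-n}+\mathrm{const}$ near $0$. By prescribing $t^{n-1}v'$, we arrange that $v''+(n-1)v'/t$ is nonnegative everywhere and at least $1$ on $(0,1]$.

For small $d$, let $P$ be a maximal $d$-separated set. For $p\in P$ put $r_p=\operatorname{dist}(p,\cdot)$ and $v_p=d^2v(r_p/d)$. Since $\cot r\le1/r$ and $v'\le0$, we have $\Delta v_p\ge0$ away from $p$, and $\Delta v_p\ge1$ on $B_d(p)\setminus\{p\}$. Where $r_p/d$ is small, $\Delta v_p\ge2n(r_p/d)^{-n-2}$. The balls $B_d(p)$ cover $S^n$, and the supports of the $v_p$ have bounded overlap.

Multiply each $v_p$ by a cut-off function that vanishes on the balls $B_{\delta d}(p')$, $p'\in P\setminus\{p\}$, and equals $1$ outside the balls $B_{2\delta d}(p')$. Let $\Phi$ be the sum of the resulting functions. On $B_{2\delta d}(p')$, the terms with $p\ne p'$ contribute $O(\delta^{-2})$ to $\Delta\Phi$, while $v_{p'}$ contributes at least $2n(2\delta)^{-n-2}$. So for a fixed small $\delta$ and all small $d$, we have $\Delta\Phi\ge1$ on $S^n\setminus P$.

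Put $u=3^{(n-2)/2}-A\Phi$, and let $\ell=u^{2/(n-2)}$ on $\{u>0\}$. For a suitable constant $A=A(n)$,
$$\mathrm{scal}_{\ell^2g_0}\ge\tfrac{4(n-1)}{n-2}\,A\,3^{-(n+2)/2}>n(n-1).$$

Outside the balls $B_{\delta d}(p)$ we have $\Phi=O(d^2)$, so $\ell\ge2$ for small $d$. In each of these balls, $u$ is an increasing function of $r=r_p$. It vanishes at a radius $a$ comparable to $d^{1+2/n}$, and $\ell\ge2$ for $r\ge Ca$, with $C$ independent of $d$.

Since $a/d\to0$, there is an increasing diffeomorphism $\varrho\colon(a,\delta d)\to(0,\delta d)$ with $\varrho'\le\ell$ and $\varrho\le r$, such that $\varrho=r$ near $\delta d$. Where $\ell\ge1$, we clearly have $\sin\varrho\le\ell\sin r$. Where $\ell<1$, we have $r\le Ca$, and for small $d$
$$\sin\varrho\le\ell\,(r-a)\le\ell\sin r.$$
Applying $\varrho$ radially in each ball thus defines a $1$-Lipschitz diffeomorphism from $(\{u>0\},\ell^2g_0)$ onto $(S^n\setminus P,g_0)$. Let $g$ be the pushforward of $\ell^2g_0$. ∎

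**(iii) Open questions.** We do not characterize the finite sets with rigid complement. We also do not know whether the spin assumption can be removed from Theorem 1. That assumption holds automatically in the Conjecture, in Theorem 2 and in Corollary 3.
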